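# Log-Sobolev inequalities imply Lipschitz transport for log-concave measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Lipschitz image of the Gaussian measure satisfies a log-Sobolev inequality. We prove the converse for every log-concave measure on $\mathbb R^n$, with a loss of one factor $\log n$. We also bound the derivative of the Brenier map onto an arbitrary log-concave measure in terms of its concentration. For isotropic targets this gives the optimal dimension-free Lipschitz bound $C\sqrt{\operatorname{diam}}$, a pointwise bound asked for by Colombo and Fathi, and optimal moment bounds.

## 1. Introduction

Throughout, $\mu$ is a log-concave probability measure with a density on $\mathbb R^n$, $\gamma$ is the standard Gaussian measure, $\|\cdot\|$ is the operator norm, and $c,C$ are positive universal constants. Let $D$ be the diameter of the support of $\mu$. Let $\tau$ and $\sigma$ be the best constants in

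$$\operatorname{Var}_\mu f\le \tau^2\int|\nabla f|^2d\mu,\qquad \operatorname{Ent}_\mu f^2\le 2\sigma^2\int|\nabla f|^2d\mu .$$

Put

$$L(\mu)=\inf\{\operatorname{Lip}(F):\ F:\mathbb R^n\to\mathbb R^n,\ F_*\gamma=\mu\}.$$

Lipschitz maps transfer Gaussian inequalities to $\mu$. In particular $\sigma\le L(\mu)$. The basic problem is to decide when such a map exists and to determine the size of $L(\mu)$.

### Previous results

- Caffarelli [4] proved that the Brenier map from $\gamma$ to $e^{-V}dy$ is $a^{-1/2}$-Lipschitz if $\nabla^2V\succeq a\,\mathrm{Id}$. Kim and Milman [10] proved the same for their heat-flow map.
- Mikulincer and Shenfeld [16] proved $L(\mu)\le CD$ using the heat flow. Gwóźdź [9] proved that the Brenier map is $D/\sqrt{2\pi}$-Lipschitz, answering a question of Kolesnikov.
- Perturbations of strongly log-concave measures are treated in [6, 8, 21], among other works.
- For the Brenier map $T$ onto an isotropic $\mu$, Colombo and Fathi [5] asked for the bound $\|\nabla T(x)\|\le C\sqrt{n+|x|^2}$. They obtained a bound of order $(n+|x|^2)^2$ under additional two-sided assumptions on $\nabla^2V$.
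- Polylogarithmic moment bounds for isotropic targets are known for the derivative of the Brownian transport map [17], whose source is Wiener space.

These global Lipschitz bounds require strong convexity, bounded support or a perturbative structure. None of these is necessary.

### New results

**Theorem 1.** *For every log-concave $\mu$ on $\mathbb R^n$,*

$$\sigma\le L(\mu)\le C\sigma\log(n+1).$$

*The upper bound is achieved by an explicit radial map, independent of $\mu$, followed by a Brenier map. Moreover, $\mu$ is a Lipschitz image of $\gamma$ if and only if $\int e^{\varepsilon|y|^2}d\mu<\infty$ for some $\varepsilon>0$.*

For the Brenier map itself, define for $p\ge1$

$$m(p)=\sup_{\operatorname{Lip}f\le1}\Big\|f-\int f\,d\mu\Big\|_{L^p(\mu)},\qquad \omega(p)=\int_1^p\frac{m(q)}{\sqrt q}\,\frac{dq}{q}.$$

The standard concentration estimates [1] give

$$m(p)\le\min\{C\tau p,\ C\sigma\sqrt p,\ D\}.\tag{1}$$

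Thus $\sup_p m(p)/\sqrt p\le CL(\mu)$. The next theorem gives a converse in which the supremum is replaced by a sum over dyadic scales.

**Theorem 2.** *The Brenier map $T$ from $\gamma$ to any log-concave $\mu$ is locally Lipschitz, and almost everywhere*

$$\|\nabla T(x)\|\le C\,\omega\big(C(n+|x|^2)\big).$$

*Consequently, by (1),*

$$\|\nabla T(x)\|\le C\tau\sqrt{n+|x|^2},$$

*and, if $D<\infty$,*

$$\operatorname{Lip}(T)\le C\min\Big\{\sqrt{\tau D},\ \sigma\log\Big(2+\frac D\sigma\Big)\Big\}.\tag{2}$$

**Theorem 3.** *For the same map and every $p\ge1$,*

$$\Big(\int\|\nabla T\|^p\,d\gamma\Big)^{1/p}\le C\tau\sqrt{p+\log n}.$$

The Kannan–Lovász–Simonovits conjecture states that $\tau\le C$ for isotropic log-concave measures. It was recently proved; see Bizeul, Klartag and Lehec [2], who build on work of Song and Zhang. We use it only to state the following consequence.

**Corollary.** *If $\mu$ is isotropic and log-concave, then*

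$$\operatorname{Lip}(T)\le C\sqrt D,\qquad \|\nabla T(x)\|\le C\sqrt{n+|x|^2},\qquad \big\|\,\|\nabla T\|\,\big\|_{L^p(\gamma)}\le C\sqrt{p+\log n}.$$

The first bound replaces $D$ by $\sqrt D$ in [9, 16]. Its order cannot be improved by any transport map, because the Lee–Vempala estimate $\sigma^2\le CD$ is sharp [13]. The second bound answers the question of Colombo and Fathi. The third is sharp in $p$ and $n$: for a product of exponential distributions, $\|\nabla T(x)\|\ge\max_i x_i$.

The usual applications follow. For example, Milman's contraction principle [20] gives, for all eigenvalues of the weighted Laplacians,

$$\lambda_k(\mu)\ge \frac{c\,\lambda_k(\gamma)}{\min\{\sigma^2\log^2(n+1),\ \tau D\}}.$$

I do not know whether the logarithm in Theorem 1 is necessary. The logarithm in (2) is necessary, and the Brenier map from $\gamma$ cannot prove Theorem 1 even in the plane.

**Proposition 4.** *For $2\le R\le\infty$, let $\mu_R$ have density proportional to $e^{-\|y\|_\infty^2/2}$ on $(-R,R)^2$. Then $\sigma(\mu_R)\le L(\mu_R)\le C$. However, the Brenier map from $\gamma$ to $\mu_R$ has Lipschitz constant at least $\frac18\log R-C$. For $R=\infty$ it is not Lipschitz.*

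### Method

Second derivatives of the Brenier potential satisfy $\mathcal Lv\ge-1$, where $\mathcal L$ is the linearized Monge–Ampère operator. Caffarelli's proof uses an additional positive term supplied by strong convexity of the target. We do without that term by showing that $\mathcal L$ has a large spectral gap on small sets (Proposition 6). This gap is at least of the order of the geometric mean of the corresponding gaps for $\gamma$ and $\mu$.

We work with the Hessian metric studied by Kolesnikov [12] and by Klartag and Kolesnikov [11].

## 2. Preliminaries

Call $\mu=e^{-V}dy$ *regular* if $V$ is smooth and $a\,\mathrm{Id}\preceq\nabla^2V\preceq b\,\mathrm{Id}$ for some $0<a\le b<\infty$. Our estimates will not depend on $a$ or $b$. **Until the end of Section 6, $\mu$ is regular and centered.** Section 7 removes these assumptions.

### Concentration and isoperimetry

We use two theorems of E. Milman for log-concave measures. The first [18] is

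$$m(2)\le\tau\le Cm(2).\tag{3}$$

The second is the main theorem of [19], combined with concavity of the isoperimetric profile [18]. Let $k\ge2$, and suppose that the $r$-neighborhood of every set of measure at least $1/2$ has measure at least $1-e^{-k}$. Then the boundary measure satisfies

$$\mu^+(A)\ge c\,\frac kr\,\mu(A)\qquad\text{whenever }\mu(A)\le e^{-k}.$$

Markov's inequality, applied to distance functions, allows $r=5m(k)$. Applying the coarea formula to $h^2$ and then Cauchy–Schwarz gives

$$\int|\nabla h|^2d\mu\ge \frac{ck^2}{m(k)^2}\int h^2d\mu\tag{4}$$

for every bounded locally Lipschitz $h$ with $\mu(h\ne0)\le e^{-k}$.

Since $m$ is nondecreasing, we also have

$$m(p)\le C\sqrt p\,\omega(2p).\tag{5}$$

### The Hessian metric

Let $\nu=e^{-W}dx$ be a probability measure with $W$ smooth, even, and $\nabla^2W\succeq\mathrm{Id}$. Then

$$\int|x|^2d\nu\le\int\langle x,\nabla W\rangle\, d\nu=n.$$

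Hence the ball $B=\{|x|\le2\sqrt n\}$ has $\nu(B)\ge3/4$.

Let $T=\nabla\phi$ be the Brenier map from $\nu$ to $\mu$, and put $H=\nabla^2\phi$. By Caffarelli's regularity theory, in the form given in [7], $T$ is a smooth diffeomorphism of $\mathbb R^n$. It satisfies

$$\log\det H-V(\nabla\phi)=-W.\tag{6}$$

Caffarelli's contraction theorem, applied to $T^{-1}$, gives $H\succeq b^{-1/2}\mathrm{Id}$. When $\nu=\gamma$, it also gives $H\preceq a^{-1/2}\mathrm{Id}$.

In particular $H$ is a complete Riemannian metric. The weighted manifold $(\mathbb R^n,H,\nu)$ has carré du champ $\Gamma(f,g)=\langle H^{-1}\nabla f,\nabla g\rangle$ and Laplacian

$$\mathcal Lf=e^{W}\operatorname{div}(e^{-W}H^{-1}\nabla f)=\operatorname{tr}(H^{-1}\nabla^2f)-\langle\nabla V(T),\nabla f\rangle.$$

We write $\Gamma(f)=\Gamma(f,f)$. Kolesnikov's formula [12] for the Bakry–Émery Ricci tensor is

$$\operatorname{Ric}(\xi,\xi)=\tfrac14\operatorname{tr}\big[(H^{-1}\partial_\xi H)^2\big]+\tfrac12\nabla^2W(\xi,\xi)+\tfrac12\nabla^2V(T)(H\xi,H\xi).$$

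Consequently

$$\operatorname{Ric}(\xi,\xi)\ge\tfrac12|\xi|^2,\tag{7}$$

with the *Euclidean* norm on the right. We also regard functions of $x$ as functions of $y=T(x)$. The Riemannian gradient $H^{-1}\nabla f$ is exactly $\nabla_yf$. Thus (7) will produce the Euclidean Dirichlet form of $\mu$.

The semigroup $P_t=e^{t\mathcal L}$ is symmetric and conservative, and $\Gamma(P_tf)\le P_t\Gamma(f)$ for $f\in C_c^\infty$ [1].

Fix smooth compactly supported cutoffs $\chi_R(x)=\chi(x/R)$ that increase to $1$. Since $H^{-1}$ is bounded and $\nabla V\in L^1(\mu)$,

$$\|\Gamma(\chi_R)\|_\infty\to0,\qquad \|\mathcal L\chi_R\|_{L^1(\nu)}\to0.\tag{8}$$

Finally, write $\delta_zf(x)=f(x+z)+f(x-z)-2f(x)$. The left side of (6) is concave in $\phi$, and its linearization is $\mathcal L$. Comparing $\phi$ with its two translates gives

$$\mathcal L\,\delta_z\phi\ge-\delta_zW,\qquad\text{and hence}\qquad \mathcal LH\succeq-\nabla^2W,\tag{9}$$

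where $\mathcal L$ acts entrywise on $H$.

## 3. The spectral gap on small sets

We first compute the dissipation of Fisher information. Theorems 1 and 2 use only the scalar case. Theorem 3 needs the matrix form of the Bakry–Émery computation; compare [14].

For a positive definite matrix $A$ and symmetric matrices $X,Y$, let

$$q_A(X,Y)=\int_0^\infty\operatorname{tr}\big[X(A+s)^{-1}Y(A+s)^{-1}\big]\,ds.$$

This is the Hessian of $\operatorname{tr}(A\log A)$. By Lieb's theorem [15], $(A,X)\mapsto q_A(X,X)$ is jointly convex. For scalars, $q_A(X,X)=X^2/A$.

**Lemma 5.** *Let $\rho_0$ be a smooth function with values in the positive definite matrices of a fixed size, constant outside a compact set. Put $\rho_t=P_t\rho_0$ and*

$$E(t)=\int\operatorname{tr}(\rho_t\log\rho_t)\,d\nu,$$

$$J(t)=\int\sum_{i,j}(H^{-1})_{ij}\,q_{\rho_t}(\partial_{x_i}\rho_t,\partial_{x_j}\rho_t)\,d\nu,\qquad I(t)=\int\sum_iq_{\rho_t}(\partial_{y_i}\rho_t,\partial_{y_i}\rho_t)\,d\mu.$$

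*Then, for $0\le s\le t$,*

$$E(s)-E(t)=\int_s^tJ,\qquad J(s)-J(t)\ge\int_s^tI,\qquad I(t)\ge4\int\|\nabla_y\sqrt{\rho_t}\|_{HS}^2\,d\mu.$$

*Proof.* Let $\Theta$ and $\iota$ be the integrands of $J$ and $I$. The values of $\rho_t$ remain in a compact set of positive definite matrices. The gradient bound for $P_t$ therefore shows that $\Theta$ is bounded. The chain rule gives

$$(\mathcal L-\partial_t)\operatorname{tr}(\rho_t\log\rho_t)=\Theta.$$

In a Riemannian orthonormal frame, write $X_i=\nabla_i\rho_t$, and let $Q(A,X)=q_A(X,X)$. Then $\Theta=\sum_iQ(\rho_t,X_i)$. Apply the Bochner commutation formula to each entry of $\rho_t$. Together with the chain rule, it gives

$$(\mathcal L-\partial_t)\Theta=\sum_{i,j}D^2Q_{(\rho_t,X_i)}\big[(X_j,\nabla_j\nabla_i\rho_t)^{\otimes2}\big]+2\sum_{i,j}\operatorname{Ric}_{ij}\,q_{\rho_t}(X_i,X_j).$$

The first sum is nonnegative by joint convexity. The matrix $(q_{\rho_t}(X_i,X_j))_{ij}$ is positive semidefinite, so by (7) the second term is at least $\iota$.

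Integrate both relations against $\chi_R\,d\nu$ and over $[s,t]$. Move $\mathcal L$ onto $\chi_R$ and use (8). This proves the first two assertions.

For the third, diagonalize $\rho_t$ at a point and use

$$\frac{\log\alpha-\log\beta}{\alpha-\beta}\ge\frac4{(\sqrt\alpha+\sqrt\beta)^2}.\qquad\blacksquare$$

**Proposition 6.** *Let $k\ge32$. If $g$ is Lipschitz and compactly supported, and $\nu(g\ne0)\le e^{-k}$, then*

$$\int\Gamma(g)\,d\nu\ge\Lambda_k\int g^2d\nu,\qquad \Lambda_k:=\frac{c\,k^{3/2}}{m(k)}.$$

*Proof.* By mollifying $(|g|-\varepsilon)_+$, we may assume that $g$ is smooth. Normalize $\int g^2d\nu=1$, and set

$$A=\{g\neq0\},\qquad f=\tfrac56g^2+\tfrac16,\qquad f_t=P_tf.$$

Apply Lemma 5 to $f$. Then $0<J(0)\le4\int\Gamma(g)\,d\nu$, and $J$ is nonincreasing. Hence

$$E(0)-E(t)\le k/8\qquad\text{for }t\le t_*:=\frac{k}{8J(0)}.$$

We claim that $f_t$ is still concentrated on a small set at these times. Let $\pi(dx,dx')=\nu(dx)P_t(x,dx')$, and consider the probability measures

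$$\pi_1=f(x)\,\pi,\qquad \pi_2=f_t(x')\,\pi.$$

By symmetry of $P_t$, the second marginal of $\pi_1$ is $f_t\nu$. It follows that the relative entropy of $\pi_1$ with respect to $\pi_2$ equals $E(0)-E(t)$.

The event $G=\{x\in A,\ f_t(x')\le4e^{k/2}\}$ has $\pi_2(G)\le4e^{-k/2}$. The data-processing inequality for the partition $\{G,G^c\}$ gives

$$\pi_1(G)\,(k/2-\log4)\le k/8+\log2.$$

Thus $\pi_1(G)\le1/3$. Since also $\pi_1(x\notin A)\le1/6$, we obtain

$$\int_{\{f_t>4e^{k/2}\}}f_t\,d\nu\ge\tfrac12.$$

The function $h=(\sqrt{f_t}-e^{k/4})_+$ therefore satisfies $\int h^2d\nu\ge1/8$. By Markov's inequality, $\nu(h\ne0)\le e^{-k/2}$. Applying (4) in the variable $y$ gives

$$I(t)\ge4\int|\nabla_yh|^2d\mu\ge\frac{ck^2}{m(k)^2}\qquad(t\le t_*).$$

Finally,

$$J(0)\ge\int_0^{t_*}I(t)\,dt\ge\frac{ck^3}{m(k)^2J(0)}.$$

Hence $J(0)\ge ck^{3/2}/m(k)$, as required. $\blacksquare$

## 4. Estimates for subsolutions

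The first estimate is a level-set iteration in the style of De Giorgi.

**Lemma 7.** *Let $v$ be smooth, with $\mathcal Lv\ge-1$ and $v_+\in L^2(\nu)$. Then, for $p\ge1$,*

$$\nu\Big(v>C\int v_+\,d\nu+C\omega(2p)\Big)\le e^{-p}.$$

*Proof.* Suppose that $s\ge0$, $k\ge32$ and $\nu(v>s)\le e^{-k}$. Put $g=(v-s)_+$. Integration by parts gives

$$\int\Gamma(\chi_Rg)\,d\nu=-\int\chi_R^2\,g\,\mathcal Lv\,d\nu+\int g^2\Gamma(\chi_R)\,d\nu\le\int g\,d\nu+o(1).$$

By Proposition 6, $\Lambda_k\int g^2d\nu\le\int g\,d\nu$. Also $(\int g\,d\nu)^2\le e^{-k}\int g^2d\nu$. Hence $\int g\,d\nu\le e^{-k}/\Lambda_k$, and Markov's inequality yields

$$\nu(v>s+e/\Lambda_k)\le e^{-k-1}.$$

Start with $k=32$ and $s=e^{32}\int v_+\,d\nu$, and iterate. The total increment is

$$\sum_{32\le k<p}\frac e{\Lambda_k}\le C\omega(2p).\qquad\blacksquare$$

To pass from tail bounds to pointwise bounds, we use a contact-set argument of Alexandrov–Bakelman–Pucci type; compare Cabré [3]. Define

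$$\beta(x_0)=\max_{z\in B}\,\langle T(x_0)-T(z),x_0-z\rangle.$$

**Lemma 8.** *Let $v$ be smooth, with $\mathcal Lv\ge-1$ and $v_+(x)=o(|x|^2)$ at infinity. For every $x_0$ and every $t\ge1$,*

$$v(x_0)\le\frac{\beta(x_0)}t+C\int v_+\,d\nu+C\omega(4t).$$

*Proof.* For $z\in B$, let

$$d_z(x)=\phi(x)-\phi(z)-\langle T(z),x-z\rangle.$$

Then $d_z\ge0$ and $d_z(x_0)\le\beta(x_0)$. Since $\phi$ is uniformly convex, $d_z-tv$ attains its minimum. A minimizer $x$ satisfies $T(x)-t\nabla v(x)=T(z)$ and belongs to the closed set

$$A=\{v\ge v(x_0)-\beta(x_0)/t\}\cap\{H-t\nabla^2v\succeq0\}.$$

Thus the image of $A$ under $G=T-t\nabla v$ contains $T(B)$.

On $A$, convexity of $V$ and the inequality $1+s\le e^s$ give

$$e^{-V(G)}\le e^{-V(T)}\,e^{t\langle\nabla V(T),\nabla v\rangle},\qquad 0\le\det\nabla G\le(\det H)\,e^{-t\operatorname{tr}(H^{-1}\nabla^2v)}.$$

Multiplying these inequalities and using (6), we get

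$$e^{-V(G)}\det\nabla G\le e^{-W-t\mathcal Lv}\le e^{t}e^{-W}\quad\text{on }A.$$

By the area formula, $3/4\le\mu(T(B))\le e^t\nu(A)$. Hence $\nu(A)>e^{-2t}$. The conclusion follows from Lemma 7 with $p=2t$. $\blacksquare$

We estimate $\beta$ by the monotonicity argument of Colombo and Fathi [5].

**Lemma 9.** *Suppose that $\nabla^2W\preceq K\,\mathrm{Id}$ on the centered ball of radius $|x|+6\sqrt n$. Then*

$$|T(x)|\le C\Big(\sqrt n\,m(2)+m\big(9K(n+|x|^2)\big)\Big).$$

*Proof.* Assume $T(x)\ne0$, and put $\xi=x+4\sqrt n\,T(x)/|T(x)|$. For $z\in\xi+B$, monotonicity gives

$$6\sqrt n\,|T(z)|\ge\langle T(z),z-x\rangle\ge\langle T(x),z-x\rangle\ge2\sqrt n\,|T(x)|.$$

Let $p=9K(n+|x|^2)$. Since $W$ is even and $|\xi|^2\le17(n+|x|^2)$,

$$\nu(\xi+B)\ge\int_Be^{-[W(z+\xi)+W(z-\xi)]/2}\,dz\ge\tfrac34e^{-K|\xi|^2/2}\ge e^{-p}.$$

Therefore $\mu(|y|\ge|T(x)|/3)\ge e^{-p}$. Now apply Markov's inequality and the bound

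$$\big\|\,|y|\,\big\|_{L^p(\mu)}\le\int|y|\,d\mu+m(p)\le\sqrt n\,m(2)+m(p).\qquad\blacksquare$$

## 5. Proofs of Theorems 1 and 2

### Proof of Theorem 2

Take $\nu=\gamma$. Let $v=\langle H\theta,\theta\rangle$ for a unit vector $\theta$. This function is bounded and positive, and $\mathcal Lv\ge-1$ by (9). Gaussian integration by parts gives

$$\int\langle H\theta,\theta\rangle\,d\gamma=\int\langle x,\theta\rangle\langle T(x),\theta\rangle\,d\gamma\le m(2).\tag{10}$$

Fix $x_0$ and put $N=n+|x_0|^2$. Lemma 9 and (5) give $|T|\le C\sqrt N\,\omega(CN)$ on $B\cup\{x_0\}$. Hence $\beta(x_0)\le CN\omega(CN)$.

Lemma 8 with $t=N$, together with (5) and (10), now gives $v(x_0)\le C\omega(CN)$. $\blacksquare$

### Proof of Theorem 1

We prove

$$L(\mu)\le C\log(n+1)\,\sup_{p\ge1}\frac{m(p)}{\sqrt p}.\tag{11}$$

The upper bound in Theorem 1 then follows from (1). The final assertion also follows. Indeed, $m(p)\le2\|\,|y|\,\|_{L^p(\mu)}$, so the integrability condition makes the supremum finite. The converse is immediate from the Gaussian tails of $\gamma$.

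By scaling, assume $m(p)\le\sqrt p$ for all $p$. Then $\omega(p)\le\log p$. Theorem 2 would leave a factor $\log|x|$ at infinity. We remove it by first compressing the tails of the Gaussian.

**Step 1: the radial map.** Define

$$w(x)=\sqrt{1+|x|^2/n},\qquad S(x)=3\sqrt{w(x)}\,x.$$

The map $S$ is a smooth diffeomorphism, and

$$\nabla S=3\sqrt w\,\Big(\mathrm{Id}+\frac{x\otimes x}{2nw^2}\Big)\succeq3\sqrt w\,\mathrm{Id}.\tag{12}$$

Let $\nu=(S^{-1})_*\gamma$. Up to an additive constant, its potential is $|S|^2/2-\log\det\nabla S$. Explicitly,

$$W=\frac{9n}2(w^3-w)-\Big(\frac n4-1\Big)\log(n+|x|^2)-\log\Big(\frac{2n}3+|x|^2\Big)+\text{const}.$$

The eigenvalues of $\nabla^2(nw^3/3)$ lie in $[w,2w]$, and those of $\nabla^2(nw)$ lie in $[0,1]$. Since $\|\nabla^2\log(s+|x|^2)\|\le2/s$, the two logarithmic terms together have Hessian of norm at most $6$. Thus

$$3w\,\mathrm{Id}\preceq\nabla^2W\preceq33w\,\mathrm{Id}.\tag{13}$$

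In particular, Sections 2–4 apply to $\nu$.

Let $T=\nabla\phi$ be the Brenier map from $\nu$ to $\mu$. Then $T\circ S^{-1}$ pushes $\gamma$ to $\mu$. By (12), it suffices to prove

$$\|H(x)\|\le C\sqrt{w(x)}\,\log(n+1).\tag{14}$$

**Step 2: a barrier.** Lemma 9, with $K=Cw(x)$, gives

$$|T(x)|\le C\sqrt n\,w(x)^{3/2},\qquad \beta(x)\le Cn\,w(x)^{5/2}.\tag{15}$$

Let $\psi(x)=\langle x,T(x)\rangle-\phi(x)+\phi(0)$. By convexity and (15),

$$0\le\psi(x)\le\langle x,T(x)-T(0)\rangle\le Cn\,w(x)^{5/2}.$$

Since $w(sx)\ge s\,w(x)$ for $0\le s\le1$, integrating (13) along the segment $[0,x]$ gives $\langle\nabla W,x\rangle\ge w|x|^2$. Moreover $\nabla\psi=Hx$. The divergence form of $\mathcal L$ therefore gives

$$\mathcal L\psi=n-\langle\nabla W,x\rangle\le n(1+w-w^3).$$

Set $U=(1+\psi/n)^{1/5}$, so that $1\le U\le C\sqrt w$. By concavity,

$$\mathcal LU\le\tfrac15U^{-4}(1+w-w^3).$$

For $w\ge2$ the right side is at most $-cw$. For $1\le w\le2$ it is at most $1/5$. Hence, everywhere,

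$$\mathcal LU\le C-cw.\tag{16}$$

**Step 3: second differences.** Fix a unit vector $\theta$ and $0<h\le1$. Put $u=h^{-2}\delta_{h\theta}\phi\ge0$. By (9) and (13), $\mathcal Lu\ge-66w$. By (16), there are universal constants $C_1,C_2\ge1$ such that

$$v=\frac{u-C_1U}{C_2}\qquad\text{satisfies}\qquad\mathcal Lv\ge-1.$$

For fixed $h$, (15) shows that $v_+\le u=O(|x|^{3/2})$ at infinity. Thus Lemma 8 applies to $v$.

Both $\phi$ and $T$ have polynomial growth. Dominated convergence and integration by parts give, as $h\to0$,

$$\int u\,d\nu=\int\phi\;h^{-2}\delta_{h\theta}(e^{-W})\,dx\longrightarrow\int\langle T,\theta\rangle\,\partial_\theta W\,d\nu.$$

The limit is at most

$$m(2)\Big(\int(\partial_\theta W)^2d\nu\Big)^{1/2}=m(2)\Big(\int\partial_{\theta\theta}W\,d\nu\Big)^{1/2}\le C,$$

by (13) and $\int w\,d\nu\le\sqrt2$. Hence $\int v_+\,d\nu\le C$ for all small $h$.

Apply Lemma 8 at $x$ with $t=n\,w(x)^{5/2}$. By (15), $v(x)\le C\log(2n\,w(x))$. Therefore

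$$u(x)\le C\sqrt{w(x)}+C\log(2n\,w(x))\le C\sqrt{w(x)}\,\log(n+1).$$

Letting $h\to0$ proves (14). $\blacksquare$

## 6. Proof of Theorem 3

Take $\nu=\gamma$, and write $\lambda=\|H\|$ and $\bar\lambda=\int\lambda\,d\gamma$. Regularity ensures that $\lambda$ is bounded.

**Reduction to the mean.** The function $A\mapsto s^{-1}\log\operatorname{tr}e^{sA}$ is convex. Its gradient is positive definite and has trace one. By (9),

$$\mathcal L\big(s^{-1}\log\operatorname{tr}e^{sH}\big)\ge-1.$$

Apply Lemma 7, use $\omega(2p)\le C\tau\sqrt p$, and let $s\to\infty$. For a universal constant $C_0$, we obtain

$$\gamma\big(\lambda>C_0\bar\lambda+C\tau\sqrt p\big)\le e^{-p}\qquad(p\ge1).\tag{17}$$

It remains to prove $\bar\lambda\le C\tau\sqrt{\log(n+1)}$.

**Bounding the mean.** Let $\rho_0$ be an $n\times n$ matrix function as in Lemma 5, with trace one everywhere. Then $\operatorname{tr}\rho_t=1$, so $-\log n\le E(t)\le0$. Lemma 5 gives

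$$\int_0^\infty t\,I(t)\,dt\le\int_0^\infty J(s)\,ds\le\log n.$$

Set $t_0=\tau\sqrt{2C_0\log(n+1)}$. There is then a time $t\le t_0$ with $I(t)\le1/(C_0\tau^2)$. For this $t$, put

$$M=\int\sqrt{\rho_t}\,d\gamma,\qquad \eta=\|\sqrt{\rho_t}-M\|_{HS}^2.$$

We have $\|M\|_{HS}\le1$ and $\eta\le4$. The Poincaré inequality for $\mu$, applied to each entry of $\sqrt{\rho_t}$, gives

$$\int\eta\,d\gamma\le\frac{\tau^2I(t)}4\le\frac1{4C_0}.$$

Together with (17), this yields

$$\int\lambda\eta\,d\gamma\le\frac{\bar\lambda}4+4\int(\lambda-C_0\bar\lambda)_+\,d\gamma\le\frac{\bar\lambda}4+C\tau.$$

Since $H$ is bounded and $\mathcal LH\succeq-\mathrm{Id}$, Dynkin's formula gives $P_tH\succeq H-t\,\mathrm{Id}$. Also,

$$\operatorname{tr}(\rho_tH)=\|H^{1/2}\sqrt{\rho_t}\|_{HS}^2\le2\operatorname{tr}(M^2H)+2\lambda\eta.$$

Using the symmetry of $P_t$ and (10), we conclude that

$$\int\operatorname{tr}(\rho_0H)\,d\gamma\le t_0+\int\operatorname{tr}(\rho_tH)\,d\gamma\le t_0+C\tau+\frac{\bar\lambda}2.$$

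Now choose

$$\rho_0=\chi_R\,\frac{e^{sH}}{\operatorname{tr}e^{sH}}+(1-\chi_R)\frac{\mathrm{Id}}n,$$

and let $R,s\to\infty$. The left side tends to $\bar\lambda$. Thus $\bar\lambda\le2t_0+C\tau$, as required. $\blacksquare$

## 7. Removing regularity

All the derivative estimates are invariant under translation of $\mu$, so centering is harmless.

Let $\mu$ be any log-concave measure. Convolve it with $N(0,\varepsilon^2\mathrm{Id})$. By conditioning and Gaussian concentration, this increases $m(p)$ by at most $C\varepsilon\sqrt p$.

Next, multiply the density by $e^{-\delta|y|^2}$ and normalize. For small $\delta$, the new density is at most twice the old one, so $m(p)$ increases by a factor of at most $4$. The resulting measure is regular. We thus obtain regular measures $\mu_j\to\mu$ weakly, with

$$m_{\mu_j}(p)\le4m_\mu(p)+\varepsilon_j\sqrt p\quad\text{for all }p\ge1,\qquad\varepsilon_j\to0.$$

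By (3), also $\limsup_j\tau(\mu_j)\le C\tau(\mu)$.

For either of the two sources used above, the Brenier maps $T_j$ onto $\mu_j$ are locally Lipschitz, uniformly in $j$. Tightness of $(\mu_j)$ then bounds $T_j(0)$. A subsequence therefore converges locally uniformly to the gradient of a convex function that pushes the source to $\mu$. By uniqueness, the limit is the Brenier map.

The local and global Lipschitz bounds pass to the limit. The derivatives converge weak-* on bounded sets, so the bound in Theorem 3 passes to the limit by lower semicontinuity. This completes the proofs of Theorems 1–3. $\blacksquare$

## 8. Proof of Proposition 4

The normalizing constant of $\mu_R$ is $Z=8(1-e^{-R^2/2})\in[2\pi,8]$. Hence $m(p)\le C\sqrt p$ uniformly in $R$, and (11) gives $L(\mu_R)\le C$.

Suppose that the Brenier map $\nabla\phi$ from $\gamma$ to $\mu_R$ is $K$-Lipschitz, with $K\ge2$. Let $r\le R$ be finite and large. We show that $K\ge\frac18\log r-C$. We may assume $K\le\log r$.

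The Legendre transform $\Psi=\phi^*$ is $C^2$ on $(-R,R)^2$ by [7]. It is even in each variable by uniqueness of the Brenier map, and $\nabla^2\Psi\succeq K^{-1}\mathrm{Id}$. With

$$\zeta(y)=|\nabla\Psi(y)|^2-\|y\|_\infty^2,$$

the Monge–Ampère equation reads $\det\nabla^2\Psi=(2\pi/Z)\,e^{\zeta/2}$. In particular,

$$\zeta\ge-4\log K.\tag{18}$$

**Choosing a horizontal line.** A change of variables gives

$$\int_{(-r,r)^2}\frac{\det\nabla^2\Psi}{(1+|\nabla\Psi|^2)^2}\,dy\le\pi.$$

On this square, $1+|\nabla\Psi|^2\le(1+r^2)(1+\zeta_+)$. It follows that $\int_{(-r,r)^2}e^{\zeta_+/4}\,dy\le Cr^4$. We can therefore choose $s\in[\sqrt r,\sqrt r+1]$ with $\int_{-r}^re^{\zeta_+(t,s)/4}\,dt\le Cr^4$. By Jensen's inequality,

$$\int_{2\sqrt r}^r\zeta_+(t,s)\,\frac{dt}t\le C\log^2r.\tag{19}$$

**Comparing this line with the axis.** For $2\sqrt r\le t<r$, set

$$g(t)=\Psi(t,s)-\Psi(t,0).$$

Strong convexity and symmetry give $g(t)\ge s^2/(2K)$. Convexity gives $\partial_2\Psi(t,s)\ge g(t)/s$. Since $\|(t,s)\|_\infty=t$,

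$$\partial_1\Psi(t,s)\le\frac{t^2+(\partial_1\Psi(t,s))^2}{2t}\le t+\frac{\zeta_+(t,s)-g(t)^2/s^2}{2t}.$$

On the positive horizontal axis, $\partial_2\Psi=0$ and $\partial_1\Psi\ge0$. Thus (18) gives $\partial_1\Psi(t,0)\ge t-4(\log K)/t$. Subtracting,

$$g'(t)\le\frac{\zeta_+(t,s)+8\log K-g(t)^2/s^2}{2t}.$$

Consequently,

$$\Big(\frac{s^2}{g}\Big)'(t)\ge\frac1{2t}\Big(1-\frac{4K^2}{s^2}\big(\zeta_+(t,s)+8\log K\big)\Big).$$

Integrate over $[2\sqrt r,r)$. Using $0<s^2/g\le2K$, $s^2\ge r$, $K\le\log r$ and (19), we obtain

$$2K\ge\frac12\log\frac{\sqrt r}2-\frac{C\log^4r}{r}.$$

Thus $K\ge\frac18\log r-C$. Take $r=R$ if $R$ is finite, and let $r\to\infty$ otherwise. $\blacksquare$
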